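# Rounding multiflows with congestion O(log log n) in planar graphs and O(1) in bounded treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every fractional multicommodity flow in an undirected graph of treewidth $w$ can be rounded to an integral routing of all demands, losing a factor $w^{O(1)}$ in congestion. This settles the Gap-Conjecture of Chekuri, Shepherd and Weibel, with a class-dependent constant, for every class of bounded treewidth. For planar and bounded-genus graphs we lose a factor $O(\log\log n)$. This gives an $O(\log\log n)$-approximation for planar congestion minimization, an exponential improvement on randomized rounding. Both proofs, like Kumar's for demands on faces, route the demands in an intermediate supply graph.

## 1. Introduction

In *congestion minimization* we are given an undirected graph and pairs of vertices. We must join every pair by a path, minimizing the largest number of paths on an edge.

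### Previous results

Raghavan and Thompson [2] round the fractional relaxation with loss $O(\log n/\log\log n)$. In general graphs, a $(\log\log n)^{1-\varepsilon}$-approximation is impossible unless NP has randomized quasi-polynomial algorithms [3].

Chekuri, Shepherd and Weibel [4] studied the *integer flow-cut gap*: the congestion needed for an integral routing when the cut condition holds. Their **Gap-Conjecture** says that it is within a constant factor of the fractional flow-cut gap. They point out that even the version with a class-dependent constant was unknown. They also record the speculation that planar and minor-free graphs admit an $O(1)$-approximation.

Better rounding was known in special cases:

- The integer gap is at most 5 in series-parallel graphs and $2^{O(k)}$ in $k$-outerplanar graphs [4]. Unsplittable versions are known for series-parallel and outerplanar graphs [5, 6].
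- In planar graphs there are results for restricted demands or flows: fully planar instances [5], stellar-planar instances [7], uncrossed flows [8], and demands on faces [9].
- With congestion 2, a constant *fraction* of the demands can be routed in planar graphs [10] and in graphs of bounded treewidth [11].

For routing all of an arbitrary set of demands, $O(\log n/\log\log n)$ was, to our knowledge, still the best bound for planar graphs and for treewidth 3. The recent preprints [12] bound the flow-cut gap of planar and bounded-treewidth graphs by a constant, but they yield only fractional flows.

### New results

Graphs may have parallel edges. A *commodity* is a pair of terminals with a random path between them, that is, a unit flow. An *instance* is a finite list of commodities. Its *load* $x(e)$ is the expected number of paths using $e$. We freely shortcut walks to paths.

An instance is **$\gamma$-roundable** if each terminal pair can be joined by one path so that every edge $e$ lies on at most $\gamma\,(x(e)+1)$ of these paths. The paths need not come from the given distributions.

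**Theorem 1.** Every instance on a graph of treewidth at most $w$, where $w\ge1$, is $O(w^{24})$-roundable.

**Theorem 2.** Every instance on a graph of Euler genus $g$ with at most $n$ edges, where $n\ge16$, is $2^{O(g)}\cdot O(\log\log n)$-roundable. For fixed $g$, the paths can be found in expected polynomial time.

**Corollary 3.** Let $\gamma$ be the bound in either theorem.

1. The optimal congestion is at most $2\gamma\max\{1,\mathrm{LP}\}$, where LP is the fractional optimum. In particular, planar congestion minimization has an $O(\log\log n)$-approximation.
2. The integer flow-cut gap is at most $2\gamma$ times the fractional one.
3. A fractional flow with load $x$ and arbitrary demands of size at most $d_{\max}$ can be made unsplittable with load at most $2\gamma\,(x+d_{\max})$.

*Proof.* Part 1 is immediate. For part 2, if $x\le\alpha c$ with $\alpha\ge1$ and capacities $c\ge1$, then $\gamma(x+1)\le2\gamma\alpha c$.

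For part 3, round the demands in $(2^{-j-1}d_{\max},2^{-j}d_{\max}]$ separately for each $j\ge0$, treating them as unit demands. If this class has fractional load $x_j$, it gets load at most $\gamma(2x_j+2^{-j}d_{\max})$. Sum over $j$. ∎

Part 2 turns known fractional gaps into the following integer gaps.

| Supply graph | Integer flow-cut gap | Fractional result used |
|---|---|---|
| pathwidth $w$ | $w^{O(1)}$ | [13] |
| $k$-outerplanar | $k^{O(1)}$, previously $2^{O(k)}$ | [14] |
| treewidth $w$ | $O_w(1)$ | [12] |
| planar | $O(\log\log n)$ | [12] |

Theorems 1 and 2 do not depend on [12–14]. We do not prove a constant bound for planar graphs, nor the Gap-Conjecture with a universal constant.

### Method

Our proofs loosely resemble that of Kumar [1], who replaces crossing demands by a few laminar families. He routes each family separately and uses the resulting paths as a supply graph for the original demands. The congestion is the sum of the costs of the families.

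In Section 3 we use families of nested rings around clusters of faces, one family per cluster. Each scale of clusters costs $O(1)$ congestion. Random sampling already works at scale $\log n$, so only $O(\log\log n)$ scales are needed.

In Section 4 the substitute demands, called *links*, live in the laminar family of subgraphs given by a tree decomposition. We route the original demands over the links, and the links in the graph.

## 2. Tools

**Fact A (integrality of flows).** A single-commodity flow with integer supplies, any set of sinks, and load $y$ can be replaced by paths with load at most $y+1$. In particular, an instance with at most $M$ distinct terminal pairs is $M$-roundable.

**Fact B (sparse covers; [15] for planar graphs, [16, Theorem 1] in general).** For $K_h$-minor-free graphs there are positive integers $\beta=O(h)$ and $\tau=O(h^2)$ with the following property. For every $r>0$, one can find in expected polynomial time a family of vertex sets, called clusters, such that:

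- each cluster has diameter at most $\beta r$;
- each closed ball of radius $r$ lies in some cluster;
- each vertex lies in at most $\tau$ clusters.

In a rooted tree decomposition with bags $B_t$, the *adhesion* of a non-root node is $A_t=B_t\cap B_{\mathrm{parent}(t)}$. The *torso* of $t$ is $G[B_t]$ with the adhesions of $t$ and its children made into cliques. The adhesions are *captured with congestion $\kappa$* if one can choose an $a$–$b$ path in $G$ for every $t$ and every pair $\{a,b\}\subseteq A_t$, using each edge at most $\kappa$ times in total.

**Fact C (Bojańczyk–Pilipczuk [17], in the form of Geniet–Giocanti [18, Lemma 5.1]).** A connected graph of treewidth $w$ has a tree decomposition whose torsos have pathwidth at most $3w+1$ and whose adhesions are captured with congestion $O(w^4)$.

**Fact D (Beck–Fiala [19], Karp et al. [20]).** Let $Y_1,\dots,Y_J$ be finitely supported nonnegative random vectors, each of $\ell_1$-norm at most $\Delta$. There are outcomes $y_j$ of $Y_j$ with $\sum_j y_j\le\sum_j\mathbb E Y_j+\Delta$ in every coordinate.

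*Proof.* Use a variable $p_{j,y}\ge0$ for each outcome. Require $\sum_y p_{j,y}=1$, and bound each coordinate of $\sum p_{j,y}\,y$ by its initial value. Take a vertex of this polytope and fix the integral variables.

Suppose $q>0$ fractional variables remain, belonging to $J'$ vectors, and $M$ coordinate constraints remain. Then $2J'\le q\le J'+M$, so $M\ge1$. Summing over the fractional variables,
$$\sum(1-p_{j,y})\|y\|_1\le\Delta(q-J')\le\Delta M.$$
Hence some remaining coordinate can increase by at most $\Delta$, however these variables are set. Drop its constraint and repeat. ∎

## 3. Planar and bounded-genus graphs

We prove Theorem 2. Assume $G$ is connected and cellularly embedded in a surface of Euler genus $g$. Write $P_i$ for the random path of commodity $i$, and $x_i(e)=\Pr[e\in P_i]$.

Edge sets are added modulo 2. For a set $S$ of faces, $\partial S$ is the set of edges with exactly one side in $S$. Every vertex has even degree in $\partial S$, and every closed walk in the dual graph crosses $\partial S$ an even number of times.

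### 3.1 Preparation

We make three reductions.

1. Take a vertex of the polytope of path weights that route every commodity with load at most $x$. At most $n$ commodities then use more than one path. Route the others on their single paths, at cost at most $x$, and remove them.
2. The cycle space modulo the sets $\partial S$ has $2^g$ elements. So the paths of a commodity fall into at most $2^g$ classes, where two paths in one class sum to some $\partial S$. Condition each $P_i$ on its most likely class. Loads grow by a factor of at most $2^g$.
3. Replace each edge of current load $y$ by $\max\{1,\lceil y\rceil\}$ parallel edges drawn side by side. Each path uses a uniformly random copy. The new faces are digons, so the paths of a commodity still lie in one class.

Now there are at most $n^2$ edges and all loads are at most 1. It suffices to find a routing of congestion $(g+1)^{O(1)}\cdot O(\log\log n)$.

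Let $F$ be the set of faces and $d$ the distance in the dual graph. For faces $a,b$, fix a shortest dual path $\pi(a,b)=\pi(b,a)$, regarded as a set of edges of $G$. Put
$$\mu_i(a,b)=\sum_{e\in\pi(a,b)}x_i(e),\qquad\text{so that}\qquad\sum_i\mu_i(a,b)\le d(a,b).\tag{1}$$

Sample a path $R_i$ from each $P_i$, independently, and put
$$h_i(a,b)=|R_i\cap\pi(a,b)|\bmod 2.$$
Let $L=\lceil2\log_2|F|\rceil+1$. A sum $X$ of independent indicators satisfies $\Pr[X\ge t]\le2^{-t}$ for $t\ge6\,\mathbb EX$. So, with probability at least $1/2$,
$$|\{i:h_i(a,b)=1\}|\le6\,d(a,b)+L\qquad\text{for all }a,b\in F.\tag{2}$$
Fix a sample satisfying (2).

**Parity rule.** *If the edges of a closed dual walk have total $x_i$-weight less than 1, then the walk crosses $R_i$ an even number of times.*

Indeed, some outcome of $P_i$ avoids the walk, and this outcome differs from $R_i$ by a set $\partial S$.

### 3.2 Clusters

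The dual graph excludes $K_h$ as a minor for some $h=O(\sqrt g+1)$. Take $\beta,\tau$ from Fact B. Put $r_j=(2\beta)^j$, and let $m\ge1$ be least with $r_m\ge L$. Then $m=O(\log\log n)$.

The clusters of level 0 are the single faces. For $1\le j\le m+1$, the clusters of level $j$ are those of Fact B for radius $r_j$. Clusters of different levels count as distinct.

Give each cluster $C$ a centre $o_C\in C$. We write $\mu_i(C,C')$ and $h_i(C,C')$ for the values at the centres. The *depth* of a face $a$ in $C$ is $\delta_C(a)=d(a,F\setminus C)$, which is infinite if $C=F$. The *core* of a level-$j$ cluster consists of its faces of depth greater than $r_j/2$.

Let $C$ have level $j\le m$. A cluster $C'$ of level $j+1$ is *above* $C$ if $o_C\in C'$. The diameter of $C$ is at most $\beta r_j=r_{j+1}/2$. This and Fact B give:

- **(C1)** At most $\tau$ clusters are above $C$, and their centres are within distance $\beta r_{j+1}$ of $o_C$.
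- **(C2)** If $C$ meets the core of a level-$(j+1)$ cluster $C'$, then $C'$ is above $C$.
- **(C3)** Some level-$(j+1)$ cluster $p(C)$ contains $C$ in its core. Take one containing the ball of radius $r_{j+1}$ about $o_C$.

Commodity $i$ is **bound** to $C$ if some $C'$ above $C$ satisfies
$$\mu_i(C,C')\ge\tfrac14,\qquad\text{or}\qquad j=m\ \text{ and }\ h_i(C,C')=1.$$
By (1), (2), (C1) and $L\le r_m$, at most $Kr_j$ commodities are bound to $C$, where $K=21\tau\beta^2$.

### 3.3 Rings

Let $C$ have level $j\in\{1,\dots,m\}$. The $r_j/2$ sets
$$\{a:\delta_C(a)\ge\theta\},\qquad\theta=r_j/2+1,\dots,r_j,$$
are nested. Call their boundaries *rings*. Depth changes by at most 1 across an edge. Hence the rings of $C$ are edge-disjoint, and both sides of a ring edge lie in $C$.

Give each commodity $i$ bound to $C$ one of these sets, called $C^i$, using each value of $\theta$ at most $2K$ times. Note that $C^i$ lies in the core of $C$.

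The supply graph $W_i$ of commodity $i$ consists of:

- the ring $\partial C^i$, for every cluster $C$ of level $1,\dots,m$ to which $i$ is bound;
- the edges incident with a face $a$, whenever $i$ is bound to the level-0 cluster $\{a\}$;
- the edges $e$ with $x_i(e)\ge1/2$.

Every edge lies in at most $2K\tau m+2K+2$ of the graphs $W_i$. All of them can be constructed in expected polynomial time for fixed $g$. So the following lemma proves Theorem 2.

**Lemma 4.** $W_i$ contains a path between the terminals of commodity $i$.

*Proof.* Fix $i$ and write $h=h_i$. Call a cluster *bound* if $i$ is bound to it, and *free* otherwise. Fix an order on the clusters.

A *chain* for a face $a$ is a sequence $C_0=\{a\},C_1,\dots,C_m$ in which $C_j$ has level $j$ and contains $a$ in its core. By (C2), each entry is above the previous one. The *value* of the chain is $\sum_{j=1}^m h(C_{j-1},C_j)$ modulo 2.

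A chain is *admissible* if each $C_j$ with $j\ge1$ follows the first applicable rule:

1. If $C_{j-1}$ is bound, then $C_j=p(C_{j-1})$.
2. If $a\in C^i$ for some bound cluster $C$ of level $j$, then $C_j$ is the first such cluster.
3. Otherwise, $C_j$ is any free cluster of level $j$ with $a$ in its core.

Rule 3 can always be followed. Some cluster contains the ball of radius $r_j$ about $a$, so $a$ has depth greater than $r_j$ in it. If this cluster were bound, rule 2 would apply.

*Step 1: all admissible chains for $a$ have the same value.*

Let $(C_j)$ and $(C'_j)$ be admissible. We claim that wherever $C_j\ne C'_j$, both were chosen by rule 3. We use induction on $j$. If one of $C_{j-1},C'_{j-1}$ is bound, then they are equal, and rule 1 gives $C_j=C'_j$. If both are free, rule 2 either gives the same cluster in both chains or applies to neither. This proves the claim.

So, at an index $j$ where the chains differ, $C_{j-1},C'_{j-1},C_j,C'_j$ are all free. Transform one chain into the other one entry at a time. Every intermediate sequence is a chain.

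When an entry $j<m$ changes, let $A$ and $B$ be the current entries at $j-1$ and $j+1$. The value changes by
$$h(A,C_j)+h(C_j,B)+h(A,C'_j)+h(C'_j,B).\tag{3}$$
The clusters $A,C_j,C'_j$ are free, so each of the four dual paths has $x_i$-weight less than $1/4$. Together they form a closed walk. By the parity rule, (3) is zero.

When $j=m$, let $B$ be any level-$(m+1)$ cluster with $a$ in its core. Again (3) is zero. Freeness at level $m$ gives $h(C_m,B)=h(C'_m,B)=0$, so the value does not change. This completes Step 1.

Let $z(a)$ be the common value, and put
$$S=\{a:z(a)=1\},\qquad J=R_i+\partial S.$$
The set $J$ has the same odd-degree vertices as $R_i$, so it contains a path between the terminals.

*Step 2: $J\subseteq W_i$.*

Let $e\notin W_i$ have sides $a$ and $b$, possibly equal. Then $\{a\}$ and $\{b\}$ are free. We can choose admissible chains for $a$ and $b$ with the same entries $C_1,\dots,C_m$:

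- Rule 1 gives the same cluster for both faces.
- So does rule 2, because $e$ lies on no ring $\partial C^i$.
- In rule 3, use a cluster containing the ball of radius $r_j$ about $a$. Its core also contains $b$.

With $o=o_{C_1}$, we get $z(a)+z(b)=h(a,o)+h(b,o)$. The closed walk formed by $e$, $\pi(b,o)$ and $\pi(o,a)$ has $x_i$-weight less than $\frac12+\frac14+\frac14=1$. By the parity rule, $e\in R_i$ if and only if $z(a)\ne z(b)$. Hence $e\notin J$. ∎

## 4. Bounded treewidth

We first prove a gluing statement. We then treat pathwidth before treewidth, as in [17, 18].

### 4.1 The gluing statement

Fix a rooted tree decomposition of $G$ whose adhesions have size at most $k$, where $k\ge1$, and are captured with congestion $\kappa$.

Assign each edge to one node whose bag contains its ends. For every non-root node $t$ and pair $\{a,b\}\subseteq A_t$, add a new edge $e_t(a,b)$, called a *wire*, and assign it to the parent of $t$. By convention, $e_t(a,a)$ is the trivial path.

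Let $H_t$ be the graph on $B_t$ formed by the edges assigned to $t$, including wires. Let $G_t$ be the union of the graphs $H_u$ over the subtree rooted at $t$. A vertex of $V(G_t)\setminus A_t$ occurs only in bags of this subtree, and all its edges lie in $G_t$.

**Proposition 5.** Let $Z$ be a vertex set containing all adhesions, and let $\gamma\ge1$. Suppose that, for every $t$, every instance on $H_t$ with terminals in $Z$ is $\gamma$-roundable. Then every instance on $G$ with terminals in $Z$ is $O((\kappa+1)k^7\gamma)$-roundable.

It suffices to prove the bound $O(k^7\gamma)$ in the graph with wires. The given instance has load zero on the wires, and at the end we replace each wire by its capturing path.

A commodity is *local at $t$* if its terminals lie in $B_t$ and its path always lies in $G_t$.

**Lemma 6.** Under the hypotheses of Proposition 5, every instance of local commodities with terminals in $Z$ is $(\gamma+k^2+1)$-roundable in the graph with wires.

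*Proof.* Assign each commodity to one node at which it is local.

Take a path in $G_t$ with ends in $B_t$, and cut it at all its vertices in $B_t$. Each part is either an edge of $H_t$ or a path in $G_c$ between two vertices of $A_c$, for a child $c$ of $t$. Call the latter a *$c$-piece*. Replacing each such piece by the corresponding wire gives the *projection* of the path to $H_t$.

Cut all commodity paths in this way, and cut the pieces recursively. Let $y_c(a,b)$ be the expected number of $c$-pieces between $a$ and $b$. Put $y(e)=y_c(a,b)$ if $e=e_c(a,b)$, and $y(e)=0$ if $e$ is not a wire. The projections of the $t$-pieces and of the commodities assigned to $t$ have total load $x+y$ on $H_t$.

Process the nodes from the root down. For each pair $\{a,b\}\subseteq A_t$, node $t$ receives from its parent at most $\gamma\,y_t(a,b)$ requests for an $a$–$b$ path. The projected $t$-pieces, scaled by $\gamma$, route these requests fractionally. Round them in $H_t$ by Fact A, one pair at a time. Round the projected commodities of $t$ using the hypothesis on $H_t$.

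An edge $e$ of $H_t$ is now used at most
$$\gamma\,(x(e)+y(e))+\gamma+k^2$$
times. If $e=e_c(a,b)$, pass $\lfloor\gamma y(e)\rfloor$ of its uses to $c$ as requests, or all of them if there are fewer. At most $\gamma x(e)+\gamma+k^2+1$ uses remain on $e$. ∎

### 4.2 Making commodities local

A *climber* consists of a non-root node $c$, a vertex $s\in V(G_c)\setminus A_c$, and a random path from $s$ that ends at its first vertex in $A_c$.

**Lemma 7.** Consider climbers of total load $x$. Each can be replaced by a sequence of local commodities leading from $s$ to a fixed vertex of $A_c$, so that:

- their terminals other than $s$ lie in adhesions;
- their paths lie in $G_{\mathrm{parent}(c)}$;
- the total load, over all climbers, is $O(k^5)(x+1)$.

*Proof.* **Steps.** For each climber, attach a new leaf $u_0$ with bag $\{s\}$ below the topmost node containing $s$. Let $u_0,u_1,\dots,u_\ell=c$ be the path up the tree. Let $v_j$ be the first vertex of the random path in $A_{u_j}$.

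Before reaching $A_{u_j}$, the path stays in $V(G_{u_j})\setminus A_{u_j}$, which is disjoint from all later adhesions. So the vertices $s=v_0,v_1,\dots,v_\ell$ exist and occur in this order, possibly with repetitions.

The subpath from $v_j$ to $v_{j+1}$ is a *step at $u_j$*, of *type* $(u_j;v_j,v_{j+1})$. It lies in $G_{u_{j+1}}$ and has its ends in $B_{u_{j+1}}$.

The *mass* $\nu$ of a type is the expected number of steps of that type, over all climbers. A type is *big* if $\nu\ge1/k^2$, and *small* if $0<\nu<1/k^2$. There are at most $k^2$ types at a node $u$, so its small types have total mass at most 1.

The tree path of a climber is not random. Hence, if there are any steps at $u$, their total mass is at least 1. In that case fix a big type $(u;a_u,b_u)$.

**Links.** A link $\lambda$ is a local commodity with a capacity $\omega_\lambda\ge1$. There are two kinds.

- Each big type $(u;a,b)$ gives an *up-link* from $a$ to $b$, of capacity $k^2\nu$. Its path is a random step of that type. It is local at the parent of $u$.
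- Each non-root node $t$ and ordered pair $(a,b)\in A_t^2$ gives a *side-link* $[t;a,b]$. Its capacity and path are defined next.

A step of big type is *simulated* by its up-link. A step of small type $(u;a,b)$, with $t=\mathrm{parent}(u)$, is simulated by three links:
$$[u;a,a_u],\qquad(u;a_u,b_u),\qquad[t;b_u,b].$$
The *detour* of this small type is the following random walk from $b_u$ to $b$ in $G_t$. Go backwards along a random step of type $(u;a_u,b_u)$, cross the wire $e_u(a_u,a)$, and take a random step of type $(u;a,b)$.

The path of the side-link $[t;b',b]$ is a mixture. It gives weight 1 to the wire $e_t(b',b)$. It gives weight $\nu$ to the detour of each small type whose third link is $[t;b',b]$. The capacity of the side-link is the total weight. This link is local at the parent of $t$.

The links have two properties.

**(L1)** *Sending $\omega_\lambda$ units along every link $\lambda$ gives load at most $3k^2(x+1)$.*

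Up-links contribute at most $k^2x$. The backward steps in detours contribute at most $k^2x$, because the small types at $u$ have mass at most $1\le k^2\nu(u;a_u,b_u)$. The forward steps in detours contribute at most $x$. Each wire gets at most 1 more from detours and at most 2 from its own side-links.

**(L2)** *Simulating all steps uses each link $\lambda$ at most $2\omega_\lambda$ times in expectation.*

An up-link is used at most $\nu+1$ times. A side-link is used at most once as a first link and $\omega_\lambda-1$ times as a third link.

Give link $\lambda$ the *cost* $1/\omega_\lambda\le1$. The cost of a step is the cost of its simulation, which is at most 3. The steps at a node $u$ involve at most $3k^2$ links. By (L2), their expected total cost is at most $6k^2$.

**Jobs.** For a given climber, call $(j,v)$ a *station* if $\Pr[v_j=v]\ge1/k$. Every layer $j$ has a station, and $(0,s)$ is one.

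Each station $(j,v)$ with $j<\ell$ defines a random *job*. Condition the path on $v_j=v$, and take its steps $\sigma_1,\dots,\sigma_q$ from layer $j$ until it next reaches a station or layer $\ell$.

Along any one path, these runs of steps are disjoint. Conditioning multiplies probabilities by at most $k$. So, over all jobs of all climbers:

- link $\lambda$ is used at most $2k\omega_\lambda$ times in expectation;
- the steps at any one node have expected total cost at most $6k^3$.

**Shortening the jobs.** If $\sigma_2,\dots,\sigma_q$ have total cost less than 1, leave the outcome unchanged.

Otherwise let $p$ be least such that $\sigma_2,\dots,\sigma_p$ have total cost at least 1. Choose $l\in\{2,\dots,p\}$ with probability proportional to the cost of $\sigma_l$. Keep $\sigma_1,\dots,\sigma_{l-1}$, and then *jump* by a side-link to a station in the layer where $\sigma_l$ starts.

The probability of choosing $l$ is at most the cost of $\sigma_l$. Hence the expected number of jumps at any node is at most $6k^3$. Link $\lambda$ is therefore used at most $2k\omega_\lambda+6k^3\le8k^3\omega_\lambda$ times in expectation.

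Every outcome now has cost at most $3+1+1=5$. It ends at a station of a later layer, or in layer $\ell$.

**Rounding.** Represent an outcome by the vector whose $\lambda$-coordinate is its number of uses of $\lambda$, divided by $\omega_\lambda$. The $\ell_1$-norm of this vector is the cost. By Fact D, we can choose one outcome for every job so that each link $\lambda$ is used at most $(8k^3+5)\omega_\lambda$ times.

Each climber starts at $(0,s)$ and follows the chosen outcomes until it reaches layer $\ell$. It uses each of its jobs at most once. The links it traverses are the required local commodities, and their paths lie in $G_{\mathrm{parent}(c)}$. The load bound follows from (L1). ∎

*Proof of Proposition 5.* For a commodity with random path $P$ and terminals $s,s'$, choose a deepest node $t$ with $\Pr[P\subseteq G_t]\ge1/2$.

If $s\in B_t$, put $a=s$. Otherwise $s\in V(G_c)\setminus A_c$ for a child $c$ of $t$. By the choice of $t$, the path $P$ meets $A_c$ with probability greater than $1/2$. Condition on this event and follow $P$ from $s$ until it reaches $A_c$. This defines a climber. Treat $s'$ in the same way.

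These climbers have total load at most $4x$. By Lemma 7, local commodities lead from $s$ and $s'$ to fixed vertices $a,a'\in B_t\cap Z$, along paths in $G_t$.

Add one more commodity, from $a$ to $a'$. Its walk goes back to $s$ along the first sequence, follows $P$ conditioned on $P\subseteq G_t$, and continues to $a'$ along the second sequence. This commodity is local at $t$.

We have replaced every commodity by a sequence of local commodities with terminals in $Z$. The total load is $O(k^5)(x+1)$. Lemma 6 now gives the bound $O(k^7\gamma)$ in the graph with wires. ∎

### 4.3 Bounded pathwidth

**Proposition 8.** Every instance on a graph of pathwidth at most $W$, where $W\ge1$, is $O(W^{13})$-roundable.

*Proof.* We obtain bounds $\gamma_w$ for pathwidth at most $w$, where $0\le w\le W$, with $\gamma_0=1$ and
$$\gamma_w\le(1+1/W)\,\gamma_{w-1}+O(W^{12}).\tag{4}$$
This gives $\gamma_W=O(W^{13})$.

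Let $X_1,\dots,X_q$ be a path decomposition with nonempty bags of size at most $w+1$. Assign each edge to one bag containing its ends. For an interval $I$ of indices, let $G\langle I\rangle$ consist of the vertices of these bags and the edges assigned to them.

Call $I$ *joined* if some bag $X_j$ with $j\in I$ lies in a single component of $G\langle I\rangle$. If $I$ is not joined, each component misses a vertex of each bag. In that case $G\langle I\rangle$ has pathwidth at most $w-1$.

Starting from $\{1,\dots,q\}$, repeatedly remove the shortest joined prefix. This gives intervals $I_1,\dots,I_p$ and a remainder that is not joined. Let $j_l\in I_l$ witness that $I_l$ is joined, and let $f_l=\max I_l$. Put
$$Z=\bigcup_{l=1}^p\,(X_{j_l}\cup X_{f_l}).$$
The bags meeting a component of $G-Z$ form an interval that avoids every $f_l$. This interval lies in some $I_l\setminus\{f_l\}$ or in the remainder, and none of these is joined. So $G-Z$ has pathwidth at most $w-1$.

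*Instances with terminals in $Z$.* Put $j_0=1$ and $j_{p+1}=q$. Use the coarser decomposition
$$B_l=\bigcup_{j_l\le j\le j_{l+1}}X_j,\qquad l=0,\dots,p.$$
Its adhesions are $X_{j_1},\dots,X_{j_p}$. The pairs in $X_{j_l}$ can be joined inside $G\langle I_l\rangle$, and these graphs are edge-disjoint. So $\kappa\le(W+1)^2$.

Each $B_l$ contains at most $3(W+1)$ vertices of $Z$. Indeed, such a vertex lies in $X_{j_l}$, in $X_{j_{l+1}}$, or, if $l\ge1$, in $X_{f_l}$. By Fact A, Proposition 5 applies with $\gamma=9(W+1)^2$ and $k=W+1$. Thus instances with terminals in $Z$ are $O(W^{11})$-roundable.

*General instances.* First take the commodities whose path meets $Z$ with probability less than $1/(W+1)$. Condition each on avoiding $Z$, which multiplies loads by at most $1+1/W$. Route them in $G-Z$ by induction.

For the other commodities we move the terminals to $Z$, as in the rerouting technique of [4, 11]. Condition each path on meeting $Z$. Its initial and final segments give unit flows from both terminals to $Z$, with total load at most $(W+1)x$. By Fact A, all these terminals can be joined to $Z$ by paths with load at most $(W+1)x+1$.

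For each commodity, these two paths and its original random path form a random walk between two fixed vertices of $Z$. This gives an instance with terminals in $Z$ and load at most $(W+2)x+1$. Round it and attach the paths back to the original terminals. The resulting load is $O(W^{12})(x+1)$, which proves (4). ∎

### 4.4 Proof of Theorem 1

We may assume $G$ is connected. Take the decomposition of Fact C. Each adhesion is a clique in a torso, so it has at most $3w+2$ vertices. Each $H_t$ is, up to parallel edges, a subgraph of a torso, so it has pathwidth at most $3w+1$.

By Proposition 8, we may apply Proposition 5 with $Z=V(G)$, $\gamma=O(w^{13})$, $k=3w+2$ and $\kappa=O(w^4)$. Every instance on $G$ is therefore $O(w^{24})$-roundable. ∎
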